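\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Op}{O_{\prec}}

\title[The Lyapunov Spectrum of Large Transfer Matrices]{Sharp Asymptotics and Universality for the Lyapunov Spectrum of Large Transfer Matrices}
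\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Lyapunov spectrum of the one-dimensional block Anderson model with $W\times W$ Wigner blocks down to the scale of individual gaps. At every bulk energy, each gap equals an explicit constant times $1/W$, with relative error $O(W^{-1/2+\epsilon})$. The constants do not depend on the law of the entries, which may be Bernoulli, and the estimates are uniform as the coupling $\lambda$ tends to zero. In particular the localization length is asymptotic to $4\lambda^{-2}W^2\sin^2\theta_E$ for an explicit angle $\theta_E$. This sharpens the lower bound $c/W$ which Drogin proved for GOE blocks. The proof rests on an approximate Hamilton--Jacobi equation for the volumes of isotropic subspaces, whose backward characteristics contract the hyperbolic metric.
\end{abstract}

\maketitle

\section{Introduction}

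Let $M_1,M_2,\ldots$ be independent copies of a random matrix in $\Sp_{2W}(\R)$ with $\E\log\|M_1\|<\infty$. The singular values of their product grow at deterministic rates
\[
L_k=\lim_{n\to\infty}\frac1n\log\sigma_k(M_n\cdots M_1),
\]
the Lyapunov exponents, and $L_{2W+1-k}=-L_k$. The theorems of Furstenberg \cite{Fu} and Goldsheid--Margulis \cite{GM} give conditions for these rates to be distinct, but they do not measure the gaps.

For the transfer matrices of the block Anderson model with GOE blocks, Drogin \cite{Dr} recently showed that every gap is at least $c/W$. This raises two questions. Does $W(L_k-L_{k+1})$ have a \textit{limit}, and what is it? And is the answer \textit{universal}? The method of \cite{Dr} needs a product of transfer matrices to have a density, so it does not apply to discrete entries. We answer both questions throughout the bulk of the spectrum.

\subsection{Main Results}
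For $E\in\R$ and $\lambda>0$, let $L_1\geq\cdots\geq L_{2W}$ be the Lyapunov exponents of
\begin{equation}\label{def:T}
T(A):=\begin{pmatrix}\lambda A-E\,\Id_W&-\Id_W\\ \Id_W&0\end{pmatrix},
\end{equation}
where $A$ is a Wigner matrix in the following sense.

\begin{assumption}\label{ass}
The $W\times W$ matrix $A$ is real and symmetric, and $(A_{xy})_{x\leq y}$ are independent and centered. The off-diagonal entries have a common law with variance $1/W$, and the diagonal entries have a common law. There are constants $K_m$ such that $\E|\sqrt WA_{xy}|^m\leq K_m$ for all $m\in\mathbb N$.
\end{assumption}

The \textit{bulk} is the interval $|E|<E_*(\lambda)$, where
\begin{equation}\label{def:edge}
E_*(\lambda):=\inf_{\kappa>0}\Big(2\cosh\kappa+\frac{\lambda^2}{2\sinh\kappa}\Big).
\end{equation}
This is the edge of the limiting density of states, the free convolution of an arcsine and a semicircle law. With $\alpha$ standing for $k/W$, our parameter range is
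\[
\cR:=\big\{(\lambda,E,\alpha)\in[0,\infty)\times\R\times[0,1]:\ |E|<E_*(\lambda)\ \text{ or }\ \lambda(1-\alpha)>0\big\}.
\]
For $(\lambda,E,\alpha)\in\cR$ with $\lambda>0$, the system
\begin{align}
\lambda^2&=4\tanh\kappa\,(\cosh^2\kappa-\cosh^2\ell\,\cos^2\theta),\label{sys:a}\\
E\cosh\kappa&=2\cos\theta\,(2\cosh^2\kappa-\cosh^2\ell),\label{sys:b}\\
\lambda^2(1-\alpha)&=2\sin^2\theta\,\sinh2\ell\label{sys:c}
\end{align}
has exactly one solution with $0\leq\ell\leq\kappa$ and $0<\theta<\pi$. We write $\ell=\ell(\alpha)$. This function is smooth, and $c\lambda^2\leq-\ell'(\alpha)\leq C\lambda^2$ on compact subsets of $\cR$; see Lemma \ref{lem:system}. For $E$ in the bulk, $\theta_E$ denotes the value of $\theta$ at $\alpha=1$, where $\ell=0$.

In the next three statements we fix a compact set $\cK\subset\cR$ and $\epsilon>0$. The constants $C$ and $W_0$ depend only on $\cK$, $\epsilon$ and $(K_m)$. The first theorem locates the exponents.

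\begin{theorem}\label{thm:location}
Let $A$ satisfy Assumption \ref{ass}. If $W\geq W_0$, $1\leq k\leq W$, $\lambda>0$ and $(\lambda,E,k/W)\in\cK$, then
\[
|L_k-\ell(k/W)|\leq C\lambda^2W^{-1+\epsilon}.
\]
\end{theorem}

The second theorem, which is the main result, resolves each gap.

\begin{theorem}\label{thm:gaps}
Under the same hypotheses, if $k<W$ then
\[
\Big|L_k-L_{k+1}-\frac{|\ell'(k/W)|}{W}\Big|\leq C\lambda^2W^{-3/2+\epsilon},
\]
and if $k=W$ then $L_W=\frac12(L_W-L_{W+1})$ satisfies
\[
\Big|L_W-\frac{\lambda^2}{4W\sin^2\theta_E}\Big|\leq C\lambda^2W^{-3/2+\epsilon}.
\]
\end{theorem}

By symmetry this covers all $2W-1$ gaps at every bulk energy. It also gives the localization length with its constant.

\begin{corollary}\label{cor:loc}
Let $(A_n)_{n\in\mathbb Z}$ be independent copies of a matrix satisfying Assumption \ref{ass} whose diagonal is not almost surely zero. Define $H$ on $\ell^2(\mathbb Z;\mathbb C^W)$ by
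\[
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda A_n\psi_n,
\]
and let $H_n$ be its restriction to $\{1,\ldots,n\}$. Let $W\geq W_0$, $\lambda>0$ and $I:=\{E:(\lambda,E,1)\in\cK\}$. Then for each $E\in I$, almost surely,
\[
\lim_{n\to\infty}\frac1n\log\|(H_n-E)^{-1}(1,n)\|=-L_W(E)=-\frac{\lambda^2\big(1+O(W^{-1/2+\epsilon})\big)}{4W\sin^2\theta_E}.
\]
Moreover, almost surely $H$ has pure point spectrum, and every eigenfunction with eigenvalue $E\in I$ satisfies $\limsup_{|n|\to\infty}|n|^{-1}\log\|\psi_n\|\leq-L_W(E)$.
\end{corollary}

\subsection{Examples and Discussion}
At $E=0$ we have $\theta=\pi/2$, so
\[
\ell(\alpha)=\frac12\operatorname{arsinh}\frac{\lambda^2(1-\alpha)}2,\qquad
|\ell'(\alpha)|=\frac{\lambda^2}{2\sqrt{4+\lambda^4(1-\alpha)^2}}.
\]
Since a block contains $W$ coordinates, the localization length at the center of the band is $W/L_W\sim4W^2/\lambda^2$, for GOE and Bernoulli blocks alike.

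For $|E|<2$ and small $\lambda$ one has $2\cos\theta=E+O(\lambda^2)$. Summing the gaps gives
\[
L_k=\frac{\lambda^2(W+1-k)}{(4-E^2)W}\Big(1+O\big(\lambda^2+W^{-1/2+\epsilon}\big)\Big),
\]
with no relation imposed between $\lambda$ and $W$. This is the equally spaced spectrum predicted by the Dorokhov--Mello--Pereyra--Kumar (DMPK) theory of disordered wires \cite{Be}. At fixed $\lambda$ the spacing varies with $k/W$, as the case $E=0$ shows.

At $\alpha=0$ one has $\kappa=\ell$. If also $\lambda=1$, then $x=e^{2\ell}$ solves $x^3-2x-1=E^2(x^2-x)$, the cubic found in \cite{Dr} for the top exponent.

Two parts of \cite{Dr} are not contained in our results. Its estimate on $L_1$ has error $C/W$ and needs weaker hypotheses on $A$. Its GOE gap bound holds for all $E$ and $k$, whereas for $|E|\geq E_*(\lambda)$ we treat only $k\leq(1-\delta)W$ with $\delta>0$ fixed.

\subsection{Proof Sketch}
Let the columns of $\binom XY$ span an isotropic subspace of dimension $k$. For $z=a+is$ in the upper half-plane $\HH$, measure their volume in the norm $\|x+zy\|$, and switch on the potential gradually:
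\[
F_k(t,z):=\frac12\log\det(Z^TZ+s^2Y^TY),\qquad Z=X+(\sqrt tA+a)Y.
\]
All derivatives of $F_k$ are expressed through an orthogonal projection, so they are bounded deterministically. This is why no density is needed. To leading order $f=F_k/W$ solves
\[
\partial_tf=\frac12\Big((1-\alpha)\frac{f_s}s+f_s^2-f_a^2\Big),
\]
while the deterministic part of $T(A)$ acts on $z$ by a M\"obius map.

The Hamiltonian here is not convex. However, isotropy forces two inequalities on the Hessian of $f$, and these make the backward characteristic flow a contraction in the hyperbolic metric. The system \eqref{sys:a}--\eqref{sys:c} describes a characteristic which closes up after one step. We show that in the stationary state $\nabla f$ is determined along this curve up to $W^{-1+\epsilon}$.

The gap $L_k-L_{k+1}$ is the mean growth rate of $S=2F_k-F_{k-1}-F_{k+1}$. Taking the second difference of the equation, we find that $S$ is transported along characteristics with a nonnegative source of size $1/W$. The same contraction shows that the derivatives of $S$ have size $W^{-1/2}$, and a similar one shows that the higher cumulants of $A$ cancel in $S$. The gap is therefore the integral of the source over the closed characteristic.

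\subsection{Related Work}
The literature falls into three groups.

\textit{Localization lengths.}
Fyodorov and Mirlin \cite{FM} predicted the length $W^2$ for random band matrices. Following work begun by Schenker \cite{Sc}, Drogin \cite{DrRBM} proved the upper bound for entries with a regular density, and listed the Bernoulli case as an open problem. The matching delocalization is due to Yau--Yin \cite{YY} and Erd\H os--Riabov \cite{ER}, and Ghosal--Remy \cite{GR} treat the critical window of a Gaussian model. For the block Anderson model the closest works are \cite{Dr} and that of Yin \cite{Yin}. The latter finds the localization length of bulk eigenvectors for GUE blocks, at arbitrary coupling and volume, up to factors $W^{\pm\epsilon}$. For singular laws, localization at the rate $L_W$ is known from Klein--Lacroix--Speis \cite{KLS} and Macera--Sodin \cite{MS}, without an estimate on that rate.

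\textit{Explicit Lyapunov spectra.}
Newman \cite{Ne} computed the exponents of rotation invariant ensembles. Expansions as $\lambda\to0$ at fixed $W$ appear in \cite{SB,SSB}, and R\"omer--Schulz-Baldes \cite{RSB} derive equal spacing from a random phase hypothesis. Grabsch \cite{Gr} recently found exact formulas for a continuum multichannel Schr\"odinger equation with white noise potential.

\textit{Methods.}
Writing a gap as a second difference of volumes follows Lessa \cite{Le} and \cite{Dr}. The plan of confining the stationary measure by a deterministic contraction is the one used for $L_1$ in \cite{Dr}. Hamilton--Jacobi equations for regularized log-determinants were developed by Driver--Hall--Kemp \cite{DHK} and Hall--Ho \cite{HH} to compute Brown measures. Characteristics \cite{vSW} and cumulant expansions \cite{KKP,HKR} are standard tools for local laws.

\subsection{Conventions and Use of Constants}
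Constants $C,c>0$ may depend on $\cK$ and $(K_m)$, but not on $W,\lambda,E,k$, and $W$ is always large. We write $X\prec\delta$ or $X=\Op(\delta)$ if
\[
(\E|X|^m)^{1/m}\leq C_{m,\epsilon}W^\epsilon\delta\qquad\text{for all }m\geq1,\ \epsilon>0,
\]
uniformly in all parameters and indices. Such bounds may be multiplied, and they are preserved by conditional expectations and by maxima over polynomially many indices. We write $\nabla=(\partial_a,\partial_s)$ and $\Pi^\perp=\Id-\Pi$. Derivatives of norms are upper right derivatives. Once $k$ is fixed, we set
\[
\alpha:=k/W,\qquad\beta:=(1-\alpha)/2.
\]

\section{Formulas for Lyapunov Exponents}

\subsection{A Furstenberg Formula with a Parameter}
Identify $\R^{2W}$ with $\R^2\otimes\R^W$. A vector $v$ then has components $v(x)\in\R^2$, and a matrix $\Pi$ has $2\times2$ blocks $\Pi(x,y)$, for $1\leq x,y\leq W$. Matrices of size $2\times2$, such as the matrix units $e_{ij}$, act on the first factor. The symplectic form is $\omega(v,w)=\langle Jv,w\rangle$ with $J=e_{21}-e_{12}$.

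A \textit{frame} is a matrix $\Psi=(\psi_1,\ldots,\psi_W,J\psi_W)$, where $\psi_1,\ldots,\psi_W$ is an orthonormal basis of a Lagrangian subspace. For symmetric $B$ and $z=a+is\in\HH$, let
\[
M(B,z):=\begin{pmatrix}\Id_W&B+a\,\Id_W\\0&s\,\Id_W\end{pmatrix},
\]
so that $T(A)=M(\lambda A,i)T(0)$. Apply Gram--Schmidt to the columns of $M(B,z)T(0)\Psi$. Let $u_1,\ldots,u_{W+1}$ be the resulting orthonormal vectors, and let $e^{h_j}$ be the distance from the $j$-th column to the span of the earlier ones. For $0\leq j\leq W+1$ put
\[
F_j:=\sum_{l\leq j}h_l,\qquad\Pi_j:=\sum_{l\leq j}u_lu_l^T,\qquad\pi_j:=\frac1W\sum_x\Pi_j(x,x).
\]
The matrix $M(B,z)T(0)$ multiplies $\omega$ by $s$. Hence $u_1,\ldots,u_W$ span a Lagrangian subspace, and the range of $\Pi_{W+1}$ is the $\omega$-complement of the range of $\Pi_{W-1}$. Evaluating $\omega$ on the last two columns gives
\begin{equation}\label{eq:middle}
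u_{W+1}=Ju_W,\qquad h_W+h_{W+1}=\log s.
\end{equation}

For $t\in[0,\lambda^2]$ we write $h_j(t,z)$, $u_j(t,z)$, and so on, for the values at $B=\sqrt tA$. The vectors $u_j(\lambda^2,i)$ form a new frame $\Psi'$, and $\Psi\mapsto\Psi'$ defines a Markov chain. Primed objects are built from $\Psi'$, and $\E_A$ is the expectation over $A$ with $\Psi$ fixed.

Let $\sigma(z):=1/(E-z)$, an isometry of the hyperbolic metric $|dz|/s$. Let $R_z$ be the rotation of $\R^2=\mathbb C$ given by multiplication by $(z-E)/|z-E|$. The identity $-Ex-y+zx=(z-E)(x+\sigma(z)y)$ says that $M(0,z)T(0)=|z-E|R_zM(0,\sigma(z))$. Consecutive steps of the chain are therefore related by
\begin{equation}\label{eq:glue}
\begin{aligned}
u_j'(0,z)&=R_zu_j(\lambda^2,\sigma(z)),\\
h_j'(0,z)&=h_j(\lambda^2,\sigma(z))-h_j(\lambda^2,i)+\log|z-E|.
\end{aligned}
\end{equation}

\begin{proposition}\label{prp:furst}
The chain has a stationary measure $\nu$ such that, if $\Psi\sim\nu$ is independent of $A$, then for all $z\in\HH$ and $1\leq j\leq W+1$,
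\[
L_j=\log|z-E|+\E h_j(\lambda^2,\sigma(z))-\E h_j(0,z).
\]
\end{proposition}

\begin{proof}
Start the chain from a frame whose law is invariant under $\Sp_{2W}(\R)\cap O(2W)$, and let $g=T(A_n)\cdots T(A_1)$. For $j\leq W$, the sum of $F_j(\lambda^2,i)$ over the first $n$ steps is $\log\|g\psi_1\wedge\cdots\wedge g\psi_j\|$. By the symplectic singular value decomposition, this differs from $\log(\sigma_1(g)\cdots\sigma_j(g))$ by at most $-\log|\mathfrak m|$, where $\mathfrak m$ has the law of the upper left $j\times j$ minor of the initial frame. That minor is a nonzero real analytic function on a compact connected manifold, so its logarithm is integrable.

Let $\nu$ be a weak limit point of the Ces\`aro averages of the laws of the chain. The state space is compact, the chain is Feller, and $\E_AF_j(\lambda^2,i)$ is continuous in $\Psi$. So $\nu$ is stationary and $\E F_j(\lambda^2,i)=L_1+\cdots+L_j$. Thus $\E h_j(\lambda^2,i)=L_j$ for $j\leq W$, and also for $j=W+1$ by \eqref{eq:middle}. Now take expectations in \eqref{eq:glue}.
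\end{proof}

From now on $\Psi\sim\nu$, unless stated otherwise.

\subsection{The Hamilton--Jacobi Equation}
Suppose the matrix being orthonormalized is multiplied on the left by $\Id+\varepsilon N$. The derivatives at $\varepsilon=0$ are
\begin{equation}\label{eq:rules}
\begin{gathered}
\delta F_j=\Tr(N\Pi_j),\qquad\delta\Pi_j=\Pi_j^\perp N\Pi_j+\Pi_jN^T\Pi_j^\perp,\\
\delta u_j=\Pi_j^\perp Nu_j-\Pi_{j-1}N^Tu_j.
\end{gathered}
\end{equation}
The first two follow from $F_j=\frac12\log\det\Phi^T\Phi$ and $\Pi_j=\Phi(\Phi^T\Phi)^{-1}\Phi^T$, where $\Phi$ consists of the first $j$ columns. The third follows by differentiating $\Pi_ju_j=u_j$, $\Pi_{j-1}u_j=0$ and $\|u_j\|=1$.

The derivative $\partial_G$ of the variable $B$ in a symmetric direction $G$ corresponds to $N=s^{-1}e_{12}\otimes G$. Likewise $\partial_a$ and $\partial_s$ correspond to $s^{-1}e_{12}$ and $s^{-1}e_{22}$. In particular
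\begin{equation}\label{eq:pi}
\pi_j=\begin{pmatrix}j/W-p&q\\q&p\end{pmatrix},\qquad(q,p)=\frac sW\nabla F_j.
\end{equation}
Let $\cL:=\frac12\E_G\partial_G^2$, where $G$ is a GOE matrix with $\E G_{xy}^2=(1+\delta_{xy})/W$. For any $W\times W$ matrix $Q$,
\begin{equation}\label{eq:wick}
\E_G[GQG]=W^{-1}\big((\Tr Q)\Id_W+Q^T\big).
\end{equation}

\begin{proposition}\label{prp:HJ}
For $0\leq j\leq W+1$, the function $F=F_j$ satisfies
\begin{equation}\label{eq:HJ}
2W\cL F=(W-j)\frac{F_s}s+F_s^2-F_a^2+\frac{F_{aa}-F_{ss}}2-\frac{\mathbf 1_{j=W+1}}{2s^2}.
\end{equation}
For $j\leq W$, the function $f=F/W$ and $(q,p)=s\nabla f$ satisfy
\begin{equation}\label{eq:convex}
-f_{aa}\leq f_{ss}\leq\frac{p-2p^2}{s^2},\qquad q^2\leq p\leq\frac jW.
\end{equation}
\end{proposition}

\begin{proof}
Write $\Pi_j=\left(\begin{smallmatrix}P'&Q\\Q^T&P\end{smallmatrix}\right)$ in $W\times W$ blocks. By \eqref{eq:rules}, $sF_a=\Tr Q$, $sF_s=\Tr P$, and
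\[
s^2\partial_G^2F=\Tr\big(GPG(\Id-P')\big)-\Tr(GQGQ),\qquad s^2F_{ss}=\Tr P-2\Tr P^2.
\]
Since $\Pi_j$ is a projection of rank $j$, we have $Q^TQ=P-P^2$ and $\Tr P'=j-\Tr P$. Isotropy and \eqref{eq:middle} give
\[
\Tr(P'P)-\Tr Q^2=\tfrac12\|\Pi_jJ\Pi_j\|_{HS}^2=\mathbf 1_{j=W+1}.
\]
Taking $G=\Id$ we get $s^2F_{aa}=\Tr P-2\Tr(P'P)+\mathbf 1_{j=W+1}$. On the other hand, \eqref{eq:wick} gives
\[
2Ws^2\cL F=(W-j+\Tr P)\Tr P-(\Tr Q)^2+\Tr P^2-\Tr(P'P),
\]
and \eqref{eq:HJ} follows. For $j\leq W$,
\[
-s^2F_{aa}=2\Tr Q^2-\Tr P\leq2\Tr Q^TQ-\Tr P=s^2F_{ss}.
\]
Finally $\Tr P^2\geq Wp^2$, and $0\leq\pi_j\leq\Id$ gives the bounds on $q$ and $p$.
\end{proof}

The inequalities \eqref{eq:convex} are preserved under averaging of $f$, by Jensen's inequality. For a function $f$ on $\HH$ define
\begin{equation}\label{def:HV}
\begin{gathered}
\mathsf H[f]:=\frac{\beta f_s}s+\frac{f_s^2-f_a^2}2,\qquad V[f]:=\Big(-f_a,\ f_s+\frac\beta s\Big),\\
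\mathsf G[f]:=\begin{pmatrix}-f_{aa}&f_{as}\\-f_{as}&f_{ss}-\beta/s^2\end{pmatrix}.
\end{gathered}
\end{equation}
Thus $\nabla(V[f]\cdot\nabla\phi)=\mathsf G[f]\nabla\phi+(V[f]\cdot\nabla)\nabla\phi$ for any function $\phi$. The off-diagonal part of $\mathsf G[f]$ is antisymmetric, so \eqref{eq:convex} implies
\begin{equation}\label{eq:contract}
\langle\xi,\mathsf G[f]\xi\rangle\leq s^{-2}(p-2p^2)|\xi|^2\qquad\text{for all }\xi\in\R^2.
\end{equation}
This inequality drives the contraction estimates of Section \ref{sec:stat}.

\subsection{The Closed Characteristic}
The characteristics of $\partial_tf=\mathsf H[f]$ solve
\begin{equation}\label{eq:char}
\dot a=\frac qs,\qquad\dot s=-\frac{p+\beta}s,\qquad\dot q=-\frac{(p+\beta)q}{s^2},\qquad\dot p=-\frac{p(p+2\beta)}{s^2}.
\end{equation}
The next lemma is an explicit computation, which we carry out in the appendix.

\begin{lemma}\label{lem:char}
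Let $(\lambda,E,\alpha)\in\cK$ with $\lambda>0$. There is a solution $z_*=a_*+is_*$, $q_*$, $p_*$ of \eqref{eq:char} on $[0,\lambda^2]$ with the following properties, where
\[
\pi_*:=\begin{pmatrix}\alpha-p_*&q_*\\q_*&p_*\end{pmatrix},\qquad R:=R_{z_*(0)}.
\]
\begin{enumerate}
\item $z_*(0)=E-e^{\kappa-i\theta}$, $z_*(\lambda^2)=\sigma(z_*(0))$, and $\pi_*(0)=R\pi_*(\lambda^2)R^T\geq0$.
\item $\int_0^{\lambda^2}p_*s_*^{-2}dt=2(\kappa-\ell)$ and $\int_0^{\lambda^2}\beta s_*^{-2}dt=2\ell$. If $\alpha=1$, then $\int_0^{\lambda^2}s_*^{-2}dt=\lambda^2/\sin^2\theta_E$.
\item Uniformly on $\cK$, the curve $z_*$ stays in a compact subset of $\HH$ and is Lipschitz in $\alpha$, the matrix $\pi_*$ is bounded, and $\beta+2p_*^2\geq c$.
\item There is $\lambda_1=\lambda_1(\cK)>0$ such that $p_*+\beta\geq1/4$ whenever $\lambda\leq\lambda_1$.
\end{enumerate}
\end{lemma}

\section{Basic Estimates}

A \textit{word} is a product of boundedly many matrices, each equal to some $\Pi_j$ or some matrix unit $e_{il}$. A \textit{trace observable} is a linear combination of boundedly many traces of words. A \textit{vector observable} is a linear combination of boundedly many terms $\langle v,\mathsf wv'\rangle$, where $\mathsf w$ is a word and each of $v,v'$ is one of the $u_j$ or a deterministic unit vector. In both cases the coefficients are fixed polynomials in $s$ and $1/s$.

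By \eqref{eq:rules}, both classes are closed under $\nabla$. The components of $\nabla F_j$ are trace observables, and those of $\nabla h_j$ are vector observables. For $z$ in a compact set, trace observables are $O(W)$ and vector observables are $O(1)$, for every $B$ and $\Psi$.

Let $\Delta^{xy}$ be the symmetric matrix with ones in positions $(x,y)$ and $(y,x)$ and zeros elsewhere, and let $\partial_{xy}:=\partial_{\Delta^{xy}}$. Writing $\mathfrak c_m$ for the $m$-th cumulant, define
\begin{align*}
\cN:={}&\frac12\Big(\mathfrak c_2(A_{11})-\frac2W\Big)\sum_x\partial_{xx}^2\\
&+\sum_{x\leq y}\Big(\frac{\sqrt t}4\mathfrak c_3(A_{xy})\partial_{xy}^3+\frac t{12}\mathfrak c_4(A_{xy})\partial_{xy}^4\Big).
\end{align*}
This operator vanishes in the GOE case. In general $\mathfrak c_m(A_{xy})=O(W^{-m/2})$.

\begin{lemma}\label{lem:onestep}
Let $\mathcal Z\subset\HH$ be compact. Let $\phi$ be a trace observable and $\delta=1$, or a vector observable and $\delta=W^{-1/2}$. Uniformly in deterministic frames $\Psi$, in $t\in(0,\lambda^2]$ and in $z\in\mathcal Z$,
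\begin{align}
\sup_{\mathcal Z}|\phi-\E_A\phi|&\prec\lambda\delta,\label{eq:conc}\\
\partial_t\E_A\phi&=\E_A\cL\phi+\Op(\delta),\label{eq:gen}\\
\partial_t\E_Ah_j&=\E_A(\cL+\cN)h_j+\Op(W^{-3/2}).\label{eq:genh}
\end{align}
\end{lemma}

\begin{proof}
We first bound derivatives of order $1\leq m\leq5$. For a trace observable, \eqref{eq:rules} writes $\partial_{xy}^m\phi$ as a combination of terms $\Tr(\Delta^{xy}\mathsf w_1\cdots\Delta^{xy}\mathsf w_m)$, with words that do not depend on $x,y$. A word has norm at most $1$ and Hilbert--Schmidt norm at most $\sqrt{2W}$. If $m$ is odd and $x\neq y$, each product of entries in such a trace contains an entry of an off-diagonal block $\mathsf w_l(x,y)$ or $\mathsf w_l(y,x)$. Hence
\begin{equation}\label{eq:dtrace}
|\partial_{xy}^m\phi|\leq C,\qquad\sum_{x\leq y}|\partial_{xy}\phi|^2\leq CW,\qquad\sum_{x\leq y}|\partial_{xy}^3\phi|\leq CW^{3/2}.
\end{equation}
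For a vector observable, and also for $\phi=h_j$, the terms have the form
\[
\langle v,\Delta^{xy}\mathsf w_1\cdots\mathsf w_{m-1}\Delta^{xy}v'\rangle.
\]
Here $v,v'$ belong to a family of boundedly many vectors which do not depend on $x,y$, have norm at most $1$, and are $C$-Lipschitz in each entry of $B$. Let $\chi_x$ be the sum of $|v(x)|^2$ over this family, evaluated at $B$. Then $\sum_x\chi_x\leq C$, and
\begin{equation}\label{eq:dvector}
\begin{gathered}
\sum_{x\leq y}|\partial_{xy}\phi|^2\leq C,\\
|\partial_{xy}^m\phi(B+\xi\Delta^{xy})|\leq C\min(1,\chi_x+\chi_y+\xi^2).
\end{gathered}
\end{equation}

Let $\phi^{xy}$ be obtained by replacing $A_{xy}$ with an independent copy $\tilde A_{xy}$. The moment form of the Efron--Stein inequality \cite{BBLM} states that, for $m\geq2$,
\[
\E|\phi-\E\phi|^m\leq C_m\E\Big(\sum_{x\leq y}(\phi-\phi^{xy})^2\Big)^{m/2}.
\]
Put $\xi=\lambda\max(|A_{xy}|+|\tilde A_{xy}|)\prec\lambda W^{-1/2}$. By Taylor's formula the sum is at most $C(\xi^2W+\xi^4W^2)$ for a trace observable, and at most $C(\xi^2+\xi^4W+\xi^8W^2)$ for a vector observable. This proves \eqref{eq:conc} at a fixed $z$. The supremum is controlled by applying the same bound to the $z$-derivatives of $\phi$ and using the Sobolev inequality.

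Next we use the cumulant expansion \cite{KKP,HKR}. For a centered random variable $X$, a smooth function $g$ and $\rho>0$, it says that
\[
\E Xg(X)=\sum_{m=2}^4\frac{\mathfrak c_m(X)}{(m-1)!}\E g^{(m-1)}(X)+\mathcal E,
\]
where
\[
|\mathcal E|\leq C\E|X|^5\sup_{[-\rho,\rho]}|g^{(4)}|+C\|g^{(4)}\|_\infty\big(\E X^{10}\mathbf 1_{|X|>\rho}\big)^{1/2}.
\]
Apply it, with $\rho=W^{\epsilon-1/2}$, to each term of
\[
\partial_t\E_A\phi=\frac1{2\sqrt t}\sum_{x\leq y}\E_A\big[A_{xy}(\partial_{xy}\phi)(\sqrt tA)\big].
\]
The main terms add up to $\E_A(\cL+\cN)\phi$. By \eqref{eq:dtrace} and \eqref{eq:dvector}, the remainders add up to $\Op(W^{-1/2})$ for trace observables, and to $\Op(W^{-3/2})$ for vector observables and for $h_j$. This proves \eqref{eq:genh}. The same bounds give $|\cN\phi|\leq C\delta$, and \eqref{eq:gen} follows.
\end{proof}

The next lemma turns a one-step contraction into a bound under $\nu$, uniformly in small $\lambda$.

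\begin{lemma}\label{lem:rec}
Let $X=X(\Psi)$ be a bounded function with values in a Euclidean space, and let $X'$ be its value after a fixed number of steps of the stationary chain. If
\[
|\E[X'\mid\Psi]|\leq(1-c\lambda^2)|X|+\Op(\lambda^2\delta),\qquad X'-\E[X'\mid\Psi]\prec\lambda\delta,
\]
then $X\prec\delta$.
\end{lemma}

\begin{proof}
Let $m\geq2$ be even and $Y=\E[X'\mid\Psi]$. In the Taylor expansion of $|X'|^m$ around $Y$ the linear term has mean zero, so
\[
\E|X'|^m\leq\E|Y|^m+C_m\E\big(|Y|^{m-2}|X'-Y|^2+|X'-Y|^m\big).
\]
Let $x=\|X\|_{L^m}=\|X'\|_{L^m}$, and suppose that $x\geq C_1W^\epsilon\delta$ with $C_1$ large. Then $\|Y\|_{L^m}\leq(1-c\lambda^2/2)x$. Since $\lambda$ is bounded, H\"older's inequality gives $x^m\leq(1-c\lambda^2/2+C_{m,\epsilon}C_1^{-2}\lambda^2)x^m$. This is impossible for large $C_1$.
\end{proof}

\section{Estimates on the Stationary Measure}\label{sec:stat}

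Fix $1\leq k\leq W$ with $(\lambda,E,k/W)\in\cK$, and let $z_*$ be the closed characteristic for $\alpha=k/W$. Unless another point is named, functions are evaluated at $(t,z_*(t))$. All estimates are uniform in $t\in[0,\lambda^2]$. We write
\[
f:=W^{-1}\E_AF_k,\qquad(q,p):=s\nabla f,\qquad\cD:=\cL+\dot z_*\cdot\nabla.
\]
The function $f$ depends on $\Psi$, and it satisfies \eqref{eq:convex} and \eqref{eq:contract}.

\subsection{Rigidity}

\begin{proposition}\label{prp:rigid}
We have $\pi_k-\pi_*\prec W^{-1}$. Equivalently, $V[F_k/W]+\dot z_*\prec W^{-1}$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:gen} to $\nabla F_k$, insert \eqref{eq:HJ}, and use \eqref{eq:conc} to factor the expectations of the quadratic terms. This gives
\begin{equation}\label{eq:approxHJ}
\partial_t\nabla f=\nabla\mathsf H[f]+\Op(W^{-1})
\end{equation}
on compact subsets of $\HH$, uniformly over all frames $\Psi$.

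Let $\zeta=\nabla f-(q_*,p_*)/s_*$ and $d=s_*|\zeta|$. By \eqref{eq:char}, $q_*/s_*$ is constant and $p_*/s_*$ has derivative $-\beta p_*/s_*^3$. Also $V[f]+\dot z_*=(-\zeta_1,\zeta_2)$. So \eqref{eq:approxHJ} gives $\dot\zeta=\mathsf G[f]\zeta+\Op(W^{-1})$, and by \eqref{eq:contract},
\begin{equation}\label{eq:d}
\dot d\leq s_*^{-2}(p-2p^2-p_*-\beta)\,d+\Op(W^{-1}).
\end{equation}
Since $|p-p_*|\leq d$, Lemma \ref{lem:char}(3) gives $\delta_0>0$ such that the coefficient of $d$ is at most $-c$ as long as $d\leq2\delta_0$. If $\lambda\leq\lambda_1$, it is at most $-c$ for all $d$, by Lemma \ref{lem:char}(4) and $p-2p^2\leq1/8$.

Let $X(\Psi):=\pi_k(0,z_*(0))-\pi_*(0)$. This is a traceless symmetric $2\times2$ matrix, and on such matrices the operator norm is Euclidean. By \eqref{eq:glue} and Lemma \ref{lem:char}(1), $X'$ is the conjugate by $R$ of $\pi_k-\pi_*$ at time $\lambda^2$. Thus $|X|=d(0)$ and $|\E_AX'|=d(\lambda^2)$, and $X'-\E_AX'\prec\lambda/W$ by \eqref{eq:conc}. Integrating \eqref{eq:d} gives
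\begin{equation}\label{eq:local}
|\E_AX'|\leq(1-c\lambda^2)|X|+\Op(\lambda^2/W)\quad\text{if }|X|\leq\delta_0\text{ or }\lambda\leq\lambda_1.
\end{equation}
It remains to show that the restriction $|X|\leq\delta_0$ is harmless.

\begin{claim}
If $\lambda\geq\lambda_1$, then $\nu(|X|>\delta_0)\leq C_DW^{-D}$ for every $D>0$.
\end{claim}

\begin{proof}[Proof of the claim]
We compare the stationary chain with one that starts close to the characteristic. Let $\xi_1,\xi_2$ be orthonormal eigenvectors of $\pi_*(0)$, with eigenvalues $\alpha_1,\alpha_2\geq0$, so that $\alpha_1+\alpha_2=k/W$. Let $(\mathbf e_x)$ be the standard basis of $\R^W$. The vectors $\xi_1\otimes\mathbf e_x$ for $x\leq\alpha_1W$ and $\xi_2\otimes\mathbf e_x$ for $\alpha_1W<x\leq k$ span an isotropic subspace. Choose a frame $\tilde\Psi$ whose first $k$ columns span its preimage under $M(0,z_*(0))T(0)$. Then $|X(\tilde\Psi)|\leq C/W$.

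Run chains from $\Psi\sim\nu$ and from $\tilde\Psi$ for $n$ steps, where $n$ is a constant chosen below. By \eqref{eq:local} and \eqref{eq:conc}, the second chain ends at a frame with $X\prec W^{-1}$.

In each step let $f,\tilde f$ be the functions attached to the two chains. Put $g=(f+\tilde f)/2$ and $\bar p=sg_s=(p+\tilde p)/2$. Since $\mathsf H$ is quadratic,
\[
\mathsf H[f]-\mathsf H[\tilde f]=V[g]\cdot\nabla(f-\tilde f).
\]
Starting from $z_*(\lambda^2)$ at the end of step $n$, solve $\dot z=-V[g]$ backward in time, and apply $\sigma$ to pass from the beginning of a step to the end of the preceding one. Within a step, $s^2$ increases backward at the rate $2(\bar p+\beta)\in[0,2]$, and $|\dot a|\leq1/s$. So the curve exists and stays in a compact set that depends only on $n$ and $\cK$. Since $\operatorname{Im}\sigma(z)\leq1/\operatorname{Im}z$, among any two consecutive steps there is one throughout which $s^2\leq1+2\lambda^2$.

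Along the curve let $\mathsf d=s|\nabla(f-\tilde f)|$. From $q^2\leq p\leq1$ we get
\[
\mathsf d^2=(q-\tilde q)^2+(p-\tilde p)^2\leq6\bar p\leq6.
\]
By \eqref{eq:approxHJ}, the vector $\nabla(f-\tilde f)$ has derivative $\mathsf G[g]\nabla(f-\tilde f)+\Op(W^{-1})$ along the curve. Using \eqref{eq:contract} for $g$, and $\dot s/s=-(\bar p+\beta)/s^2$, we obtain
\[
\dot{\mathsf d}\leq-\frac{\beta+2\bar p^2}{s^2}\,\mathsf d+\Op(W^{-1})\leq-\frac{\mathsf d^5}{18s^2}+\Op(W^{-1}).
\]
Between steps $\mathsf d$ changes by $\Op(W^{-1})$. This follows from \eqref{eq:glue}, the fact that $\sigma$ is an isometry, and the uniform bound \eqref{eq:conc}.

Outside an event of probability $C_{n,D}W^{-D}$, all these errors add up to at most $W^{-1/2}$. Suppose that this holds and that $\mathsf d\geq\delta_0/2$ at the final time. Then $\mathsf d\geq\delta_0/4$ at all times, so every pair of steps lowers $\mathsf d$ by at least $c\lambda_1^2\delta_0^5$, with $c$ independent of $n$. For large $n$ this contradicts $\mathsf d^2\leq6$. Hence $\mathsf d<\delta_0/2$ at the final time. By \eqref{eq:conc}, the stationary chain then ends at a frame with $|X|\leq\delta_0/2+\Op(W^{-1})$, which proves the claim.
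\end{proof}

Since $X$ is bounded, the claim shows that the inequality in \eqref{eq:local} holds under $\nu$ without restriction. Lemma \ref{lem:rec} gives $d(0)\prec W^{-1}$. Then \eqref{eq:d} gives $d(t)\prec W^{-1}$ for all $t$, and \eqref{eq:conc} completes the proof.
\end{proof}

\subsection{Comparison of Nearby Indices}
Subtract the equations \eqref{eq:HJ} for $j$ and $j-1$. Since the derivatives of each $h_l$ are bounded, we get
\begin{equation}\label{eq:h}
\cL h_j=V[F_k/W]\cdot\nabla h_j-\frac{\partial_sF_k}{2Ws}+r_j,
\end{equation}
where $r_j$ and its $z$-derivatives are $O((1+|j-k|)/W)$ on compact subsets of $\HH$.

\begin{proposition}\label{prp:near}
If $1\leq j\leq W+1$ and $|j-k|\leq\sqrt W$, then
\[
\nabla(h_j-h_k)\prec W^{-1/2},\qquad\nabla^2(h_j-h_k)\prec W^{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $\phi=h_j-h_k$. By \eqref{eq:h}, $\cL\phi=V[F_k/W]\cdot\nabla\phi$ up to a term which is $O(W^{-1/2})$ together with its derivatives. Apply \eqref{eq:gen} to $\nabla\phi$ along $z_*$. The transport term is $\Op(W^{-1})$ by Proposition \ref{prp:rigid}, and $\mathsf G[F_k/W]-\mathsf G[f]\prec W^{-1}$ by \eqref{eq:conc}. Therefore
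\begin{equation}\label{eq:grad}
\frac d{dt}\E_A\nabla\phi=\mathsf G[f]\,\E_A\nabla\phi+\Op(W^{-1/2}).
\end{equation}
Since $p-p_*\prec W^{-1}$, \eqref{eq:contract} and Lemma \ref{lem:char}(3) give
\[
\frac d{dt}|s_*\E_A\nabla\phi|\leq-c\,|s_*\E_A\nabla\phi|+\Op(W^{-1/2}).
\]
Let $X$ be the value of $s_*\nabla\phi$ at $t=0$. By \eqref{eq:glue}, $X'$ is a fixed rotation of its value at $t=\lambda^2$. So \eqref{eq:conc} and Lemma \ref{lem:rec} give $X\prec W^{-1/2}$. By \eqref{eq:grad} and \eqref{eq:conc}, $\nabla\phi\prec W^{-1/2}$ for all $t$.

Now apply \eqref{eq:gen} to $\nabla^2\phi$. Using the bound just proved, the matrix $Y=\E_A\nabla^2\phi$ satisfies
\begin{equation}\label{eq:hess}
\dot Y=\mathsf G[f]Y+Y\mathsf G[f]^T+\Op(W^{-1/2}).
\end{equation}
The Hessian $\operatorname{Hess}\phi$ in the hyperbolic metric differs from $\nabla^2\phi$ by a fixed linear function of $s^{-1}\nabla\phi$. By \eqref{eq:grad}, equation \eqref{eq:hess} therefore also holds for $Y=\E_A\operatorname{Hess}\phi$. As before,
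\[
\frac d{dt}\|s_*^2Y\|_{HS}\leq-c\,\|s_*^2Y\|_{HS}+\Op(W^{-1/2}).
\]
Under the isometry $\sigma$, the matrix $s^2\operatorname{Hess}\phi$ is conjugated by a rotation. So Lemma \ref{lem:rec} applies again, and the second bound follows.
\end{proof}

\subsection{Delocalization}
The remaining estimates of this section are needed only when $A$ is not a GOE matrix.

\begin{proposition}\label{prp:deloc}
For $j\in\{k,k+1\}$, every deterministic unit vector $w\in\R^W$, and every $x$,
\[
\sum_yw_yu_j(y)\prec W^{-1/2},\qquad\Pi_k(x,x)-\pi_*\prec W^{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $\Gamma:=s_*^{-2}\diag(p_*/2,\ p_*/2+\beta)$. Along the characteristic, the equations for $u_j$ and $\Pi_k$ become linear.

\begin{claim}
Up to errors of norm $\Op(W^{-1})$,
\[
\cD u_j=-\Gamma u_j,\qquad\cD\Pi_k=-\Gamma\Pi_k-\Pi_k\Gamma+p_*s_*^{-2}e_{11}.
\]
\end{claim}

\begin{proof}[Proof of the claim]
All identities in this proof hold up to such errors. Let $N=e_{12}\otimes G$, and let $\Pi$ be any of $\Pi_{k-1},\Pi_k,\Pi_{k+1}$. By \eqref{eq:wick} and Proposition \ref{prp:rigid},
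\begin{gather*}
\E_GN\Pi N=-\E_GN\Pi^\perp N=q_*e_{12},\\
\E_GN\Pi N^T=p_*e_{11},\qquad\E_GN^T\Pi^\perp N=(p_*+2\beta)e_{22}.
\end{gather*}
Write $u=u_j$, $P_-=\Pi_{j-1}$, $P_0=uu^T$ and $P_+=\Pi_j^\perp$. Applying \eqref{eq:rules} twice gives
\begin{align*}
s_*^2\cL u={}&-q_*(P_+e_{12}-P_-e_{21})u-p_*\big(P_++\tfrac12P_0\big)e_{11}u\\
&-(p_*+2\beta)\big(P_-+\tfrac12P_0\big)e_{22}u,\\
s_*^2\cL\Pi={}&-q_*(\Pi^\perp e_{12}\Pi+\Pi e_{21}\Pi^\perp)+p_*\Pi^\perp e_{11}\Pi^\perp-(p_*+2\beta)\Pi e_{22}\Pi.
\end{align*}
The operator $s_*^2\dot z_*\cdot\nabla$ is given by \eqref{eq:rules} with the matrix $q_*e_{12}-(p_*+\beta)e_{22}$. Adding it cancels the terms containing $q_*$, and leaves
\begin{align*}
s_*^2\cD u={}&-P_+(p_*+\beta e_{22})u-\beta P_-e_{22}u-P_0\big(\tfrac12p_*+\beta e_{22}\big)u,\\
s_*^2\cD\Pi={}&p_*\Pi^\perp e_{11}\Pi^\perp-(p_*+2\beta)\Pi e_{22}\Pi\\
&-(p_*+\beta)(\Pi^\perp e_{22}\Pi+\Pi e_{22}\Pi^\perp).
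\end{align*}
Since $P_+u=0$ and $P_0u=u$, the first expression is $-(p_*/2+\beta e_{22})u$. In the second, substitute $\Pi^\perp=\Id-\Pi$ and $e_{11}=\Id-e_{22}$. The terms $\Pi e_{22}\Pi$ cancel, and what remains is $p_*e_{11}-p_*\Pi-\beta(e_{22}\Pi+\Pi e_{22})$.
\end{proof}

By \eqref{eq:char}, $\dot\pi_*=-\Gamma\pi_*-\pi_*\Gamma+p_*s_*^{-2}e_{11}$ exactly. Let $X\in\R^2$ and $Y\in\R^{2\times2}$ be the two quantities in the proposition at $t=0$. The claim, Lemma \ref{lem:onestep} and \eqref{eq:glue} give
\begin{align*}
\E_AX'&=\mathsf MX+\Op(\lambda^2W^{-1/2}),\\
\E_AY'&=\mathsf MY\mathsf M^T+\Op(\lambda^2W^{-1/2}),
\end{align*}
with fluctuations $\Op(\lambda W^{-1/2})$ about these means. Here, by Lemma \ref{lem:char}(2),
\[
\mathsf M=R\exp\Big(-\int_0^{\lambda^2}\Gamma\,dt\Big)=R\diag\big(e^{-(\kappa-\ell)},e^{-(\kappa+\ell)}\big).
\]
Lemma \ref{lem:system} gives $\kappa\geq c\lambda^2$ and $\sin\theta\geq c$. The first bound yields $|\mathsf M\xi|^2\leq|\xi|^2-c\lambda^2\xi_2^2$. Since $R$ is the rotation by $\pi-\theta$, the second yields $\xi_2^2+(\mathsf M\xi)_2^2\geq c|\xi|^2$. Hence $\|\mathsf M^2\|\leq1-c\lambda^2$.

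Lemma \ref{lem:rec}, applied to two steps of the chain, now gives $X,Y\prec W^{-1/2}$. The linear equations and \eqref{eq:conc} extend these bounds to all $t$.
\end{proof}

\subsection{Cancellation of the Higher Cumulants}

\begin{proposition}\label{prp:cancel}
We have $\cN h_k\prec W^{-1}$ and $\cN(h_k-h_{k+1})\prec W^{-3/2}$.
\end{proposition}

\begin{proof}
Let $\varrho_j=\sum_xu_j(x)u_j(x)^T$. This symmetric matrix has trace $1$ and second column $s\nabla h_j$, so $\varrho_k-\varrho_{k+1}\prec W^{-1/2}$ by Proposition \ref{prp:near}. It therefore suffices to find one bounded deterministic linear functional $\Lambda_t$ such that
\begin{equation}\label{eq:Nlinear}
\cN h_j=W^{-1}\Lambda_t(\varrho_j)+\Op(W^{-3/2}),\qquad j\in\{k,k+1\}.
\end{equation}
Write $u=u_j$. By Proposition \ref{prp:deloc},
\[
u(x)\prec W^{-1/2},\qquad\sum_xu(x)\prec1,\qquad\Pi(x,x)-\pi_*\prec W^{-1/2}
\]
for both $\Pi=\Pi_j$ and $\Pi=\Pi_{j-1}$.

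Let $x\neq y$. By \eqref{eq:rules}, $\partial_{xy}^mF_j$ is a polynomial in the entries of $\Pi_j(x,x)$, $\Pi_j(y,y)$ and $\Pi_j(x,y)$, whose coefficients depend only on $m$ and $s$. Reversing the sign of the coordinate $y$ shows that, in each monomial, the degree $r$ in the entries of $\Pi_j(x,y)$ has the parity of $m$. The derivative $\partial_{xy}^mh_j$ is the increment of this polynomial from $\Pi_{j-1}$ to $\Pi_j=\Pi_{j-1}+uu^T$. We sum the increment of each monomial over $x\neq y$. For \eqref{eq:Nlinear} we may discard $\Op(1)$ when $m=3$, and $\Op(\sqrt W)$ when $m=4$.

If $r\geq2$, the increment is bounded by $(|\Pi_j(x,y)|+W^{-1})^{r-1}\Op(W^{-1})$. Since $\|\Pi_j\|_{HS}^2\leq2W$, the sum is $\Op(\sqrt W)$ for $r=2$ and $\Op(1)$ for $r\geq3$. Both may be discarded, as $r=2$ occurs only for $m=4$.

If $r=1$, then $m=3$. Including the terms $x=y$ changes the sum of increments by $\Op(1)$. The full sum of the monomial is $\langle b,\Pi b'\rangle$, where $b(x),b'(x)\in\R^2$ are fixed polynomial functions of $\Pi(x,x)$. The vectors $b,b'$ have norm $O(\sqrt W)$, and their increments have norm $\Op(W^{-1/2})$. Each is within $\Op(1)$, in norm, of a vector with bounded components independent of $x$. Hence $\langle b,u\rangle\prec1$ and $\langle b',u\rangle\prec1$. It follows that the increment of $\langle b,\Pi b'\rangle$ is $\Op(1)$.

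If $r=0$, then $m=4$. By Taylor expansion at $\pi_*$, the increment is a fixed linear function of $u(x)u(x)^T$ and $u(y)u(y)^T$, plus $\Op(W^{-3/2})$. After summation and multiplication by $\mathfrak c_4(A_{12})=O(W^{-2})$, this has the form \eqref{eq:Nlinear}.

Finally, $\partial_{xx}^mF_j$ is a polynomial in $\Pi_j(x,x)$. In the same way, $\partial_{xx}^2h_j$ is a fixed linear function of $u(x)u(x)^T$ plus $\Op(W^{-3/2})$, so its contribution has the form \eqref{eq:Nlinear}. The diagonal terms with $m=3,4$ contribute $O(W^{-3/2})$ by \eqref{eq:dvector}.
\end{proof}

\section{Proof of Theorems \ref{thm:location} and \ref{thm:gaps} and Corollary \ref{cor:loc}}

Take $z=z_*(0)$ in Proposition \ref{prp:furst} and differentiate along the closed characteristic. By Lemma \ref{lem:char}(1) and \eqref{eq:genh},
\begin{equation}\label{eq:master}
L_j=\kappa+\int_0^{\lambda^2}\E(\cD+\cN)h_j\,dt+\Op(\lambda^2W^{-3/2}).
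\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:location}]
By \eqref{eq:h} and Propositions \ref{prp:rigid} and \ref{prp:cancel},
\[
(\cD+\cN)h_k=-\frac{p_*}{2s_*^2}+\Op(W^{-1}).
\]
So \eqref{eq:master} and Lemma \ref{lem:char}(2) give $L_k=\kappa-(\kappa-\ell)+\Op(\lambda^2/W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
Let $S=h_k-h_{k+1}=2F_k-F_{k-1}-F_{k+1}$, and put
\[
\mathsf Q_j:=(\partial_ah_j)^2+s^{-1}\partial_sh_j-(\partial_sh_j)^2.
\]
The second difference of \eqref{eq:HJ} is the exact identity
\[
\cL S=V[F_k/W]\cdot\nabla S+\frac{\mathsf Q_k+\mathsf Q_{k+1}}{2W}+\frac{S_{aa}-S_{ss}}{4W}+\frac{\mathbf 1_{k=W}}{4Ws^2}.
\]
By Propositions \ref{prp:rigid} and \ref{prp:near},
\begin{gather*}
(V[F_k/W]+\dot z_*)\cdot\nabla S\prec W^{-3/2},\\
\nabla^2S\prec W^{-1/2},\qquad\mathsf Q_{k+1}-\mathsf Q_k\prec W^{-1/2}.
\end{gather*}
Also $\cN S\prec W^{-3/2}$ by Proposition \ref{prp:cancel}. Subtracting \eqref{eq:master} for $j=k$ and $j=k+1$, we obtain
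\begin{equation}\label{eq:gapformula}
W(L_k-L_{k+1})=g_k+\frac{\mathbf 1_{k=W}}4\int_0^{\lambda^2}\frac{dt}{s_*^2}+\Op(\lambda^2W^{-1/2}),
\end{equation}
where $g_k:=\int_0^{\lambda^2}\E\mathsf Q_k\,dt$. It remains to evaluate $g_k$.

Suppose that $k=W$. By \eqref{eq:middle} and Proposition \ref{prp:near}, $\nabla h_W=(0,\frac1{2s_*})+\Op(W^{-1/2})$. Hence $\mathsf Q_W=\frac14s_*^{-2}+\Op(W^{-1/2})$, and Lemma \ref{lem:char}(2) turns \eqref{eq:gapformula} into
\[
2WL_W=\frac{\lambda^2}{2\sin^2\theta_E}+\Op(\lambda^2W^{-1/2}).
\]

Suppose that $k<W$. Let $m=\lfloor\sqrt W\rfloor$, and choose $j_0$ so that
\[
k\in\{j_0,\ldots,j_0+m-1\}\subset\{1,\ldots,W-1\}.
\]
The set $\cR$ is relatively open. After a slight enlargement of $\cK$, formula \eqref{eq:gapformula} therefore holds for each index $j$ in this interval, with $g_j$ computed along the characteristic for $j/W$. That curve is within $CW^{-1/2}$ of $z_*$ by Lemma \ref{lem:char}(3), and $\mathsf Q_j$ is Lipschitz in $z$. So Proposition \ref{prp:near} gives $g_j-g_k\prec\lambda^2W^{-1/2}$. Averaging \eqref{eq:gapformula} over $j$,
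\[
g_k=\frac Wm(L_{j_0}-L_{j_0+m})+\Op(\lambda^2W^{-1/2}).
\]
By Theorem \ref{thm:location} and the bound $|\ell''|\leq C\lambda^2$ from Lemma \ref{lem:system}, the right side is $-\ell'(k/W)+\Op(\lambda^2W^{-1/2})$.
\end{proof}

The corollary now follows from the theory at fixed $W$.

\begin{proof}[Proof of Corollary \ref{cor:loc}]
The differences of matrices in the support of $\lambda A$ include a nonzero multiple of every $\Delta^{xy}$. So the support has no nontrivial common invariant subspace, and two of its elements differ by a matrix of rank one. Under these two conditions and a moment bound, \cite[Theorem 1]{MS} states that almost surely the spectrum is pure point and every eigenfunction decays at rate at least $L_W(E)$. This is the last assertion.

For the Green function we argue as in \cite{Dr}. Under the same two conditions, the matrices $T(A)$ generate a Zariski dense subgroup of $\Sp_{2W}(\R)$ by a theorem of Goldsheid \cite{Go}; see \cite[Section 3.2]{MS}. By \cite{GM}, their action on the span of the isotropic $j$-vectors is then strongly irreducible and proximal for each $j\leq W$. For such an action, with $\E\|T(A)\|<\infty$, the matrix coefficient of the product between any two fixed nonzero vectors almost surely grows at the top rate \cite[Part A, Chapter VI]{BL}. Here that rate is $L_1+\cdots+L_j$.

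Let $Q_n$ be the upper left $W\times W$ block of $T(A_n)\cdots T(A_1)$. Its minors are coefficients of this kind. So almost surely $Q_n$ is invertible for large $n$, and
\[
\frac1n\log\|Q_n^{-1}\|=\frac1n\log\frac{\|\wedge^{W-1}Q_n\|}{|\det Q_n|}\longrightarrow-L_W.
\]
Since $(H_n-E)^{-1}(1,n)=(-1)^{n-1}Q_n^{-1}$, Theorem \ref{thm:gaps} completes the proof.
\end{proof}

\appendix

\section{The Limiting Profile}

\subsection{Solving the System}

\begin{lemma}\label{lem:system}
For $(\lambda,E,\alpha)\in\cR$ with $\lambda>0$, the system \eqref{sys:a}--\eqref{sys:c} has a unique solution with $0\leq\ell\leq\kappa$ and $0<\theta<\pi$. The functions $\ell/\lambda^2$, $\kappa/\lambda^2$ and $\theta$ extend smoothly to $\cR$. On $\cR$, the functions $\kappa/\lambda^2$, $\sin\theta$ and $-\partial_\alpha\ell/\lambda^2$ are positive.
\end{lemma}

\begin{proof}
Fix $\lambda>0$ and $E$, and treat $\ell$ as the free variable. Put
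\[
x=\cosh^2\ell,\qquad w=\cosh^2\kappa\geq x,\qquad y=\frac{E^2w}{4(2w-x)^2}.
\]
Then \eqref{sys:b} gives $\cos^2\theta=y$, and it determines $\theta\in(0,\pi)$ exactly when $y<1$. Equation \eqref{sys:a} becomes
\begin{equation}\label{eq:kappa}
\lambda^2=4\sqrt{1-1/w}\,(w-xy).
\end{equation}
Since $y$ is nonincreasing in $w$, the right side has positive derivative in $\kappa$ wherever it is positive, and it tends to infinity. At $\kappa=\ell$ it equals $\tanh\ell\,(4\cosh^2\ell-E^2)$, which crosses $\lambda^2$ at a single point $\ell_+>0$. So \eqref{eq:kappa} has a solution $\kappa\geq\ell$ exactly when $\ell\in[0,\ell_+]$. This solution is unique, positive, and smooth in the parameters.

The remaining equation \eqref{sys:c} is
\[
n(\ell):=2\lambda^{-2}(1-y)\sinh2\ell=1-\alpha,
\]
and $n(0)=0$, $n(\ell_+)=1$. We show that $dn/d\ell>0$ wherever $n>0$, that is, wherever $x>1$ and $y<1$. With primes denoting $d/dx$, equation \eqref{eq:kappa} and the definition of $y$ give
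\begin{gather*}
bw'=y+xy',\qquad b:=1+\frac{w-xy}{2w(w-1)}>1,\\
(2w-x)y'=y\Big(2-\frac{2w+x}ww'\Big).
\end{gather*}
Eliminating $w'$,
\begin{align*}
\big((2w-x)wb+xy(2w+x)\big)y'&=y\Big(2w(1-y)+\frac{w(1-xy)}{w-1}\Big)\\
&\leq y(1-y)\frac{w(2w-1)}{w-1}.
\end{align*}
The factor in front of $y'$ exceeds $2wxy$. Hence
\[
\frac{y'}{1-y}<\frac{2w-1}{2x(w-1)}\leq\frac{2x-1}{2x(x-1)}=(\log\sinh2\ell)',
\]
as required. For $\alpha<1$ this gives existence, uniqueness, smoothness, and $\partial_\alpha\ell<0$.

For $\alpha=1$ we must have $\ell=0$. Then
\[
y=\cosh^2\kappa-\frac{\lambda^2}{4\tanh\kappa},\qquad|E|=\frac{2\sqrt y\cosh2\kappa}{\cosh\kappa},
\]
and both are increasing in $\kappa$. We have $y=1$ when $4\sinh^3\kappa=\lambda^2\cosh\kappa$. This is the minimizer in \eqref{def:edge}, and there $|E|=E_*(\lambda)$. So $y<1$ exactly in the bulk. In that case $dn/d\ell=4(1-y)/\lambda^2>0$ at $\ell=0$, and the conclusions extend to $\alpha=1$.

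Finally put $\ell=\lambda^2\hat\ell$ and $\kappa=\lambda^2\hat\kappa$, and divide \eqref{sys:a} and \eqref{sys:c} by $\lambda^2$. The resulting system is smooth in $\lambda^2$, and at $\lambda=0$ it reads
\[
4\hat\kappa\sin^2\theta=1,\qquad2\cos\theta=E,\qquad4\hat\ell\sin^2\theta=1-\alpha.
\]
For $|E|<2=E_*(0)$ the implicit function theorem gives a smooth solution for small $\lambda$, with the stated signs. It has $\ell\geq0$ by \eqref{sys:c}. It also has $\ell\leq\kappa$, since otherwise \eqref{sys:a} would give $\lambda^2<2\sin^2\theta\sinh2\ell$, contradicting \eqref{sys:c}. So it is the solution found above.
\end{proof}

\subsection{Proof of Lemma \ref{lem:char}}
Put $\rho=\lambda^{-2}\sin^2\theta$, so that $\beta=\rho\sinh2\ell$ by \eqref{sys:c}. Define
\begin{gather*}
r_0=\rho(e^{2\kappa}-\cosh2\ell),\qquad r_1=\rho(\cosh2\ell-e^{-2\kappa}),\qquad\Sigma=r_0+r_1,\\
v=\frac{r_0-r_1}{\lambda^2},\qquad\mu=\frac{2(\cosh^2\kappa-\cosh^2\ell)\cos\theta}{\lambda^2\cosh\kappa},
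\end{gather*}
and then
\begin{gather*}
p_*(t)=r_0-\beta-vt,\qquad s_*(t)^2=e^{2\kappa}\sin^2\theta-2r_0t+vt^2,\\
q_*(t)=-\mu s_*(t),\qquad a_*(t)=E-e^\kappa\cos\theta-\mu t.
\end{gather*}
The endpoint values of $p_*$ are
\[
p_0=\rho(e^{2\kappa}-e^{2\ell})\geq0,\qquad p_1=\rho(e^{-2\ell}-e^{-2\kappa})\geq0.
\]
Since $\frac d{dt}s_*^2=-2(p_*+\beta)$ and $\Sigma=2\rho\sinh2\kappa$, the function $s_*$ decreases from $e^\kappa\sin\theta$ to $e^{-\kappa}\sin\theta$. The identity $vs_*^2=p_*(p_*+2\beta)$ holds at $t=0$ by substitution, and its two sides have the same derivative. So \eqref{eq:char} holds.

For (1), equation \eqref{sys:b} says that $E=2\cosh\kappa\cos\theta+\lambda^2\mu$. Hence $z_*(\lambda^2)=e^{-\kappa+i\theta}=\sigma(z_*(0))$. Encode the traceless part of $\pi_*$ by the complex number $\zeta=\frac12-\beta-p_*+iq_*$. Conjugation by $R$ multiplies it by $e^{-2i\theta}$, so we need $e^{i\theta}\zeta(0)=e^{-i\theta}\zeta(\lambda^2)$. The real and imaginary parts of this equation are
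\[
(r_0-r_1)\cos\theta=2\mu\cosh\kappa\sin^2\theta,\qquad1-\Sigma=2\mu\sinh\kappa\cos\theta.
\]
The first is the definition of $\mu$, and the second is \eqref{sys:a}. Together they give $\mu^2\Sigma=v(1-\Sigma)$. As $\Sigma=p_0+p_1+2\beta$,
\[
\det\pi_*(0)=p_0(1-\Sigma+p_1)-\frac{1-\Sigma}\Sigma p_0(\Sigma-p_1)=\frac{p_0p_1}\Sigma\geq0.
\]
The trace of $\pi_*(0)$ is $\alpha\geq0$, so $\pi_*(0)\geq0$.

For (2), equations \eqref{eq:char} give
\begin{align*}
\int_0^{\lambda^2}\frac{p_*}{s_*^2}dt&=\log\frac{r_0+\beta}{r_1+\beta}=2(\kappa-\ell),\\
\int_0^{\lambda^2}\frac{p_*+\beta}{s_*^2}dt&=\log\frac{s_*(0)}{s_*(\lambda^2)}=2\kappa.
\end{align*}
If $\alpha=1$, then $\dot s_*=-\sqrt v$ is constant, so the integral of $s_*^{-2}$ is $\lambda^2/(s_*(0)s_*(\lambda^2))=\lambda^2/\sin^2\theta_E$.

For (3) and (4), Lemma \ref{lem:system} shows that $r_0,r_1,v,\mu$ extend smoothly to $\cR$. Moreover $r_0\geq r_1>0$ on $\cR$, and $r_0=r_1=1/2$ at $\lambda=0$. Since $p_*\geq0$ and $p_*+\beta\geq r_1$, both statements follow from the compactness of $\cK$. \qed

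\end{document}
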